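\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage{enumitem}
\usepackage[left=1.3in,right=1.3in,top=1.2in,bottom=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\dist}{\operatorname{dist}}
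\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}

\begin{document}

\title[Scalar curvature comparison with zero Euler characteristic]{Scalar curvature and dihedral angle comparison for targets with zero Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the comparison theorem of Wang, Xie and Yu for scalar curvatures, mean curvatures and dihedral angles to targets with zero Euler characteristic. The only restriction that remains concerns the non-symmetric odd dimensional spheres in the de Rham decomposition of the target. These are allowed when they are convex hypersurfaces, are quarter-pinched, or contain a suitable totally geodesic hypersurface. As an application, we prove Gromov's conjecture that all compact symmetric spaces, including all compact Lie groups with bi-invariant metrics, are area-extremal.
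\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Llarull \cite{Llarull}, one cannot enlarge both the metric and the scalar curvature of a round sphere. Gromov asked which other spaces are extremal in this sense, first among closed manifolds \cite{Gromov96} and later among manifolds with corners \cite{GromovDozen}. Goette and Semmelmann \cite{GS} proved extremality for closed manifolds with non-negative curvature operator. Their result was sharpened by Listing \cite{Listing}, extended to smooth boundary by Lott \cite{Lott}, and extended to polyhedral boundary by Wang, Xie and Yu \cite[Theorems 1.6 and 1.7]{WXY}. The comparison theorem of \cite{WXY} requires the target to have nonzero Euler characteristic. This excludes all closed odd dimensional manifolds and all compact Lie groups of positive dimension. The purpose of this paper is to remove that hypothesis, up to a condition on one type of de Rham factor, and to settle the following conjecture.

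\begin{conjecture}[{Gromov \cite{Gromov96}; see \cite[Introduction]{Goette}}]\label{conj}
Let $(M,g)$ be a compact oriented symmetric space and $(N,\bar g)$ a closed connected oriented Riemannian manifold. If $f\colon N\to M$ is an area-non-increasing spin map of nonzero $\widehat A$-degree and $\Sc(\bar g)\geq \Sc(g)\circ f$, then $\Sc(\bar g)=\Sc(g)\circ f$.
\end{conjecture}

Here $f$ is a \emph{spin map} if $w_2(TN)=f^*w_2(TM)$, and it is \emph{area-non-increasing} if $\|\wedge^2df\|\leq1$. Its \emph{$\widehat A$-degree} is
\[ \deg_{\widehat A}(f)=\int_N\widehat A(N)\wedge f^*[M], \]
where $[M]\in H^{\dim M}(M,\partial M)$ is the orientation class.

For $M=G/K$ of compact type, the conjecture was proved in \cite{GS} when $\rk G=\rk K$. When $\rk G-\rk K=1$ and $\dim M\equiv1\pmod 4$, there are partial results based on a mod $2$ index; see \cite{Goette}, which corrects the odd dimensional statement of \cite{GS}, and \cite{Listing}. Odd dimensional convex hypersurfaces were treated by spectral flow in \cite{LSW}. Lockman and Zeidler \cite{LZ} obtained products of strictly convex hypersurfaces and a torus. Frenck, Schick and Sch\"onlinner \cite{FSS} obtained products of convex hypersurfaces and a closed manifold as in \cite{GS}. For compact semisimple groups, Sun and Dai \cite{SunDai} proved extremality among left-invariant metrics. To our knowledge the conjecture was open for every compact simple Lie group of rank at least two. In a different direction, the spin hypothesis has recently been removed when the target is a round sphere or a strictly convex Euclidean domain \cite{WWXZ}. We keep it throughout.

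We now fix our conventions, which are essentially those of \cite{WXY}. A \emph{manifold with polyhedral boundary} is locally modeled on convex polyhedra, so its dihedral angles are less than $\pi$. Its codimension one faces are assumed to be embedded, and the boundary may be empty. The unit ball has positive mean curvature. A \emph{polytope map} $f\colon N\to M$ is a Lipschitz map that is smooth away from the codimension three faces, preserves the codimension of each open face, and takes adjacent codimension one faces $\bar F_i,\bar F_j$ of $N$ into distinct faces $F_i,F_j$ of $M$. We write $f^\partial=f|_{\partial N}$. Statements that involve $df$ refer to points where $f$ is smooth.

Suppose that $M$ is compact, with non-negative curvature operator and convex faces. We shall see in Proposition \ref{prop:structure} that its universal cover is a Riemannian product
\begin{equation}\label{eq:split}
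\widetilde M=\R^k\times X_1\times\dots\times X_l\times Q,
\end{equation}
where $Q$ is compact with $\chi(Q)\neq0$, and the $X_i$ are closed and irreducible with $\chi(X_i)=0$. The condition $\chi(M)\ne0$ means exactly that $k=l=0$. We call $X_i$ an \emph{exceptional factor} of $M$ if it is not a symmetric space. An exceptional factor is diffeomorphic to an odd dimensional sphere. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $(N,\bar g)$ and $(M,g)$ be compact connected oriented Riemannian manifolds with polyhedral boundary. Suppose that
\begin{enumerate}[label=$(\alph*)$]
\item the curvature operator of $g$ is non-negative,
\item every codimension one face of $M$ has non-negative second fundamental form,
\item every exceptional factor $X$ of $M$, if there is any, has one of the following properties:
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $X$ is isometric to the boundary of a Euclidean convex body;
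\item for some $\kappa>0$, the curvature operator of $X$ is at least $\kappa$ and its sectional curvatures are less than $4\kappa$;
\item $X$ contains a closed connected embedded totally geodesic hypersurface with nonzero Euler characteristic.
\end{enumerate}
\end{enumerate}
Let $f\colon N\to M$ be a spin polytope map with $\deg_{\widehat A}(f)\neq0$ such that
\begin{enumerate}[label=$(\arabic*)$]
\item $\Sc(\bar g)\geq\|\wedge^2df\|\cdot\Sc(g)\circ f$ on $N$,
\item $H_{\bar g}(\bar F_i)\geq\|df^\partial\|\cdot H_g(F_i)\circ f$ on each codimension one face $\bar F_i$,
\item the dihedral angles satisfy $\theta_{ij}(\bar g)\leq\theta_{ij}(g)\circ f$ on each codimension two face.
\end{enumerate}
Then equality holds in $(1)$, $(2)$ and $(3)$. Moreover:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item If $\dim N=\dim M$, $\Ric(g)>0$ and $\Sc(\bar g)\geq\|df\|^2\cdot\Sc(g)\circ f$, then $f\colon(N,c\bar g)\to(M,g)$ is a Riemannian covering for some constant $c>0$.
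\item The same conclusion holds if $\dim N=\dim M$ and $0<\Ric(g)<\frac12\Sc(g)\,g$.
\item If $g$ is flat, then $\bar g$ is Ricci flat.
\end{enumerate}
\end{theorem}

Condition $(c)$ is vacuous when $\chi(M)\neq0$, which is the case considered in \cite{WXY}. It is also vacuous when $M$ is locally symmetric. The unweighted form of the comparison reads as follows.

\begin{corollary}\label{cor:special}
Assume $(a)$--$(c)$. Let $f\colon N\to M$ be an area-non-increasing spin polytope map with $\deg_{\widehat A}(f)\neq0$ and $\|df^\partial\|\leq1$. If
\[ \Sc(\bar g)\geq\Sc(g)\circ f,\qquad H_{\bar g}(\bar F_i)\geq H_g(F_i)\circ f,\qquad\theta_{ij}(\bar g)\leq\theta_{ij}(g)\circ f, \]
then all three are equalities. If in addition either $0<\Ric(g)<\frac12\Sc(g)\,g$, or $\Ric(g)>0$ and $\|df\|\leq1$, then $f$ is a Riemannian submersion.
\end{corollary}

\begin{theorem}\label{thm:symmetric}
Conjecture \ref{conj} holds, more generally for all closed connected oriented locally symmetric spaces $M$ of non-negative sectional curvature. If $M$ has no local Euclidean factor and $\dim M\geq3$, then $f$ is a Riemannian submersion.

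In particular, let $g$ be a bi-invariant metric on a compact connected semisimple Lie group. Any metric $\bar g$ with $\bar g\geq g$ on $2$-vectors and $\Sc(\bar g)\geq\Sc(g)$ is equal to $g$.
\end{theorem}

The statement one would most like to have is Theorem \ref{thm:main} without condition $(c)$. We neither prove nor disprove it. What is missing is the case of an arbitrary metric with non-negative curvature operator on an odd dimensional sphere, a problem also raised in \cite{FSS}. Cases (B) and (C) are partial answers to it that need no Euclidean embedding. Case (B) covers an open set of metrics, and case (C) covers all metrics with positive curvature operator and a reflection symmetry.

Let us outline the proof. As in \cite{LZ,FSS}, we twist the Dirac operator of $N$ by a family of bundles parametrized by a torus. The family must detect the fundamental class of $M$, and its curvature must be no larger than that of the spinor bundle of $M$. The main new step is to construct such a family on every compact symmetric space. For a simply connected Lie group with fundamental representations $\pi_1,\dots,\pi_r$ and Maurer--Cartan form $\vartheta$, it is the tensor product of the connections $d+t_i\pi_i(\vartheta)$, $t_i\in[0,1]$. The highest weight of $\pi_1\otimes\dots\otimes\pi_r$ is that of the spin representation, and this makes the curvature estimate sharp. For $G/K$ we use one circle for each pair of fundamental representations exchanged by the involution, together with one further virtual representation of a double cover of $K$.

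To treat the boundary, we adapt to curved targets the smooth approximation of Brendle \cite{Brendle}, Brendle--Wang \cite{BW} and Bi \cite{Bi}. We therefore need index theory only on manifolds with smooth boundary, and we do not use the index theorem of \cite{WXY}.

The paper is organized as follows. Section \ref{sec:estimates} contains the curvature and boundary estimates. In Section \ref{sec:structure} we prove the splitting \eqref{eq:split}. Sections \ref{sec:symmetric} and \ref{sec:spheres} construct the families of bundles on symmetric spaces and on odd dimensional spheres. In Section \ref{sec:index} we compute the index, and in Section \ref{sec:proofs} we prove the results above.

\section{Estimates of curvature terms on manifolds with polyhedral boundary}\label{sec:estimates}

\subsection{Dominated curvature forms}

In this subsection, $R$ is a non-negative algebraic curvature operator on a Euclidean vector space $T$. Thus $R=\sum_a\gamma_a\otimes\gamma_a$ for some $2$-forms $\gamma_a$, and the Bianchi identity says that $\sum_a\gamma_a\wedge\gamma_a=0$. The trace $\tr R=\sum_a|\gamma_a|^2$ is half the scalar curvature. For a linear map $L\colon T'\to T$ of Euclidean spaces, we have
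\begin{equation}\label{eq:trace}
\tr L^*R=\sum_a|L^*\gamma_a|^2\leq\|\wedge^2L\|^2\tr R.
\end{equation}
Clifford multiplications are skew-Hermitian with $c(v)^2=-|v|^2$, and a $2$-form $\gamma$ acts by $c(\gamma)=\sum_{i<j}\gamma(e_i,e_j)c(e_i)c(e_j)$.

\begin{definition}
A $2$-form $\cF$ on $T$ with values in the skew-Hermitian endomorphisms of a Hermitian vector space is \emph{$R$-dominated} if
\[ \Big\|\sum_{i<j}\bar c(e_i)\bar c(e_j)\otimes\cF(Le_i,Le_j)\Big\|\leq\frac12\big(\tr R\cdot\tr L^*R\big)^{1/2} \]
for every linear map $L\colon T'\to T$ and every Clifford module $\bar c$ of $T'$. Here $\{e_i\}$ is an orthonormal basis of $T'$.
\end{definition}

The $R$-dominated forms make up a convex set, invariant under change of sign and under unitary conjugation. Domination passes to direct sums, to direct summands and to $\cF\otimes1$. Part (2) of the next lemma is the estimate of \cite{GS,Listing}, stated for a general twisting bundle.

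\begin{lemma}\label{lemma:dom}
\begin{enumerate}[label=$(\arabic*)$]
\item If $\cF_i$ is $R_i$-dominated for $i=1,2$, then $\cF_1+\cF_2$ is $(R_1+R_2)$-dominated. In particular, so is $\cF_1$.
\item If $\cF=\sum_a\gamma_a\otimes\tau_a$ with $\tau_a$ skew-Hermitian and $-\sum_a\tau_a^2\leq\frac14\tr R$, then $\cF$ is $R$-dominated.
\item The spinor curvature $\pm\frac12\sum_a\gamma_a\otimes c(\gamma_a)$ of $R$ is $R$-dominated.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from $\sqrt{a_1b_1}+\sqrt{a_2b_2}\leq\sqrt{(a_1+a_2)(b_1+b_2)}$. Since $\bar c(\gamma)^2=-|\gamma|^2+\bar c(\gamma\wedge\gamma)$, the Bianchi identity gives $-\sum_a\bar c(L^*\gamma_a)^2=\tr L^*R$. Hence
\[ \Big|\sum_a\big\langle(\bar c(L^*\gamma_a)\otimes\tau_a)\varphi,\varphi\big\rangle\Big|\leq(\tr L^*R)^{1/2}\big(\tfrac14\tr R\big)^{1/2}|\varphi|^2 \]
by the Cauchy--Schwarz inequality. The operator on the left is Hermitian, so this proves (2). Part (3) is the case $\tau_a=\pm\frac12c(\gamma_a)$, for which $-\sum_a\tau_a^2=\frac14\tr R$.
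\end{proof}

For $f\colon N\to M$ as in Theorem \ref{thm:main}, let $R$ be the curvature operator of $M$ and $A$ the shape operator of its faces. We set
\[ \Sc_f=2\big(\tr R\cdot\tr f^*R\big)^{1/2},\qquad H_f=\|A\circ df^\partial\|_{\tr}, \]
where $\|\cdot\|_{\tr}$ is the sum of the singular values. By \eqref{eq:trace} and $A\geq0$,
\begin{equation}\label{eq:weak}
\Sc_f\leq\|\wedge^2df\|\cdot\Sc(g)\circ f,\qquad H_f\leq\|df^\partial\|\cdot H_g\circ f.
\end{equation}

\subsection{Manifolds with smooth boundary}\label{sec:smooth}

Let $W$ be a compact Riemannian manifold with smooth boundary and inner unit normal $u$. Let $V$ be a Euclidean vector bundle over $W$ with a metric connection, and $\nu$ a unit section of $V$ over $\partial W$. Let $\cS$ be a Hermitian bundle with a unitary connection and with parallel, mutually anticommuting Clifford actions $\bar c$ of $TW$ and $c$ of $V$. The Dirac operator $D=\sum_i\bar c(e_i)\nabla_{e_i}$ satisfies
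\[ D^2=\nabla^*\nabla+\tfrac14\Sc+\cK,\qquad\cK=\sum_{i<j}\bar c(e_i)\bar c(e_j)\cF(e_i,e_j), \]
where $\cF$ is the twisting curvature. Over $\partial W$, put $\cB=\sqrt{-1}\,\bar c(u)c(\nu)$. This is a Hermitian involution that anticommutes with $\bar c(u)$ and commutes with $\bar c(e)$ for $e$ tangent to $\partial W$. Hence each of the conditions $\cB\varphi=\pm\varphi$ is a self-adjoint local elliptic boundary condition for $D$; see \cite{BB}.

\begin{lemma}[cf. \cite{Lott,Brendle}]\label{lemma:bochner}
If $D\varphi=0$ and $\cB\varphi=\pm\varphi$ on $\partial W$, then
\[ \int_W\Big(|\nabla\varphi|^2+\big\langle(\tfrac14\Sc+\cK)\varphi,\varphi\big\rangle\Big)+\frac12\int_{\partial W}\big(H-\|\nabla\nu\|_{\tr}\big)|\varphi|^2\leq0. \]
\end{lemma}
\begin{proof}
Let $\{e_\alpha\}$ be an orthonormal frame of $\partial W$, and set $P=\sum_\alpha\bar c(u)\bar c(e_\alpha)\nabla_{e_\alpha}$. Since $D\varphi=0$, we have $\nabla_u\varphi=P\varphi$. So the integral over $W$ equals $-\int_{\partial W}\langle P\varphi,\varphi\rangle$. The involution $\cB$ anticommutes with $\bar c(u)\bar c(e_\alpha)$, and $(\nabla\cB)\cB=-\bar c(\nabla u)\bar c(u)-c(\nabla\nu)c(\nu)$. It follows that
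\begin{align*}
2\langle P\varphi,\varphi\rangle&=\sum_\alpha\big\langle\bar c(u)\bar c(e_\alpha)(\nabla_{e_\alpha}\cB)\cB\varphi,\varphi\big\rangle\\
&=H|\varphi|^2-\sum_\alpha\big\langle\bar c(u)\bar c(e_\alpha)c(\nabla_{e_\alpha}\nu)c(\nu)\varphi,\varphi\big\rangle.
\end{align*}
In a singular value frame for $\nabla\nu$, the last sum is bounded by $\|\nabla\nu\|_{\tr}|\varphi|^2$.
\end{proof}

\subsection{Manifolds with polyhedral boundary}

The constructions in this subsection are those of Bi \cite[Section 2]{Bi}, which build on \cite{Brendle,BW} and concern metrics on a convex polytope. We give the proofs because here the target is curved and $N$ is arbitrary.

Let $N$ be compact and connected. Denote by $N^{(p)}$ the union of its faces of codimension at least $p$, and put $d=\dist(\cdot,N^{(3)})$, with $d=\infty$ if $N^{(3)}$ is empty. Patching affine functions in charts, we find smooth functions $x_i\geq0$ comparable to $\dist(\cdot,\bar F_i)$, with $dx_i\neq0$ along $\bar F_i$. Near $\bar F_i$, put $u_i=\nabla x_i/|\nabla x_i|$. As in any convex polyhedron, a point at which all $x_i$, $i\in I$, are small lies within $C\max_{i\in I}x_i$ of $\bigcap_{i\in I}\bar F_i$. By convexity of the corners, there is a vector field $\zeta$ with $\langle\zeta,u_i\rangle>0$ along every $\bar F_i$.

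Fix a smooth convex function $\Phi\colon\R\to[0,\infty)$ with $\Phi(0)=1$, $\Phi'<0$ on $(-\infty,1)$ and $\Phi=0$ on $[1,\infty)$. For large $\lambda$, set
\[ N_\lambda=\Big\{\sum_i\Phi(\lambda x_i)\leq1\Big\}. \]
This domain is disjoint from $N^{(2)}$ and agrees with $N$ outside the $C/\lambda$-neighborhood of $N^{(2)}$. Call $\bar F_i$ \emph{active} at a point if $\lambda x_i\leq1$ there. Let $B_\lambda\subset\partial N_\lambda$ be the set where at least two faces are active. Outside $B_\lambda$, the boundary of $N_\lambda$ lies in the faces of $N$.

\begin{lemma}\label{lemma:domain}
For large $\lambda$, the domain $N_\lambda$ is a deformation retract of $N$ and has smooth boundary. With $C$ independent of $\lambda$, the following hold.
\begin{enumerate}[label=$(\arabic*)$]
\item The second fundamental form of $\partial N_\lambda$ is at least $-C$.
\item There are numbers $\epsilon_\lambda\to0$ such that, for all $w\in H^1(N_\lambda)$,
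\[ \int_{B_\lambda}w^2\leq\epsilon_\lambda\|w\|_{H^1}^2,\qquad\int_{\partial N_\lambda}\frac{w^2}d\leq C\|w\|_{H^1}^2. \]
\item Suppose $w_\lambda\geq0$, $\int_{N_\lambda}w_\lambda^2=1$ and $\int_{N_\lambda}|\nabla w_\lambda|^2\to0$. Then $w_\lambda$ converges to a positive constant in $L^2_{\mathrm{loc}}(N\setminus N^{(2)})$ and in $L^2_{\mathrm{loc}}(\partial N\setminus N^{(2)})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a_i=-\Phi'(\lambda x_i)|\nabla x_i|\geq0$. On $\partial N_\lambda$, the sum $\sum a_i$ is bounded above and below by positive constants. Pairing with $\zeta$ shows that the same holds for $|\sum a_iu_i|$. So $\partial N_\lambda$ is smooth, its inner normal is
\[ u=\frac{\sum a_iu_i}{|\sum a_iu_i|}, \]
and $\langle u,\zeta\rangle\geq1/C$. The flow of $\zeta$ gives the retraction. Since $\Phi''\geq0$, the Hessian of $\sum\Phi(\lambda x_i)$ is at least $-C\lambda$, while its gradient has length at least $\lambda/C$. This proves (1).

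The bound on $\langle u,\zeta\rangle$ makes the domains $N_\lambda$ uniformly Lipschitz. Thus there are uniformly bounded extension operators $H^1(N_\lambda)\to H^1(N)$, and uniformly bounded trace maps to $L^q(\partial N_\lambda)$ for some $q>2$. The area of $B_\lambda$ tends to zero, so H\"older's inequality gives the first estimate in (2). The divergence theorem for $d^{-1}w^2\zeta$ gives
\[ \int_{\partial N_\lambda}\frac{w^2}d\leq C\int_{N_\lambda}\Big(\frac{w^2}{d^2}+|\nabla w|^2+w^2\Big). \]
The second estimate now follows from Hardy's inequality in codimension at least three, applied to the extension of $w$. For (3), the extensions of $w_\lambda$ subconverge weakly in $H^1(N)$ and strongly in $L^2(N)$ and $L^2(\partial N)$. Any limit is non-negative, has norm one and has zero gradient.
\end{proof}

Now let $f\colon N\to M$ be a polytope map. Let $V\subset TM$ be a parallel subbundle that contains the inner unit normal $v_i$ of every face $F_i$. Extend $v_i$ to a unit section of $V$ near $F_i$. Projecting an inward vector field to $V$, we obtain a unit section $\xi$ of $V$ near $\partial M$ with $\langle\xi,v_i\rangle>0$ along every $F_i$. We use the same letters for the pullbacks by $f$. Their covariant derivatives are bounded, because $f$ is Lipschitz.

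\begin{lemma}\label{lemma:section}
Suppose that $H_{\bar g}\geq H_f$ and $\theta_{ij}(\bar g)\leq\theta_{ij}(g)\circ f$. Then there are sequences $\lambda_p\to\infty$ and $\epsilon_p\to0$, and smooth unit sections $\nu_p$ of $f^*V$ over $\partial N_{\lambda_p}$, such that
\begin{enumerate}[label=$(\arabic*)$]
\item $\langle\nu_p,\xi\rangle>0$,
\item on each compact subset of $\bar F_i\setminus N^{(2)}$, we have $\nu_p=v_i$ for large $p$,
\item $\displaystyle\int_{\partial N_{\lambda_p}}\big(\|\nabla\nu_p\|_{\tr}-H\big)_+w^2\leq\epsilon_p\|w\|^2_{H^1}$ for all $w\in H^1(N_{\lambda_p})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For non-antipodal unit vectors $a,b$, let $t\mapsto\Gamma(a,b,t)$, $t\in[0,1]$, be the shortest spherical geodesic from $a$ to $b$. The map $\Gamma$ is smooth. Fix a small $\delta>0$ and let $\lambda\gg\delta^{-2}$. We first define a section $\nu^0$ on $\partial N_\lambda\cap\{d>\delta^2/2\}$, where at most two faces are active.

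Where only $\bar F_i$ is active, put $\nu^0=v_i$. There $\|\nabla\nu^0\|_{\tr}=H_f\leq H$. Where $\bar F_i$ and $\bar F_j$ are active, we are within $C/\lambda$ of a codimension two face contained in both. Hence the angles $\alpha=\angle(u_i,u_j)$ and $\beta=\angle(v_i,v_j)$ satisfy $\beta\leq\alpha+C/\lambda$, and $\alpha$ stays away from $0$ and $\pi$. Write $u=\Gamma(u_i,u_j,t)$. The function $t$ is smooth and $|dt|\leq C\lambda$. Put $\nu^0=\Gamma(v_i,v_j,t)$. The two definitions fit together smoothly, since $t=0$ where $a_j=0$ and $t=1$ where $a_i=0$. Differentiating along $\partial N_\lambda$, we get
\[ \nabla u=\alpha\,dt\otimes e+O(1),\qquad\nabla\nu^0=\beta\,dt\otimes e'+O(1) \]
with unit vectors $e,e'$. By Lemma \ref{lemma:domain}(1),
\[ \|\nabla\nu^0\|_{\tr}\leq\|\nabla u\|_{\tr}+C\leq H+C\quad\text{on }B_\lambda\cap\{d>\delta^2/2\}. \]

Choose a smooth function $s\colon N\to[0,1]$ with $s=0$ on $\{d\leq\delta^2\}$, $s=1$ on $\{d\geq\delta\}$ and $|ds|\leq C/(d\,|\log\delta|)$. Put $\nu=\Gamma(\xi,\nu^0,s)$, understood as $\xi$ where $s=0$. The section $\nu^0$ lies in the open hemisphere centered at $\xi$, hence so does $\nu$. On this hemisphere, $\Gamma(\xi,\cdot,s)$ multiplies the polar angle by $s$ and is therefore $1$-Lipschitz. Thus
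\[ \|\nabla\nu\|_{\tr}\leq\|\nabla\nu^0\|_{\tr}+C|ds|+C\cdot 1_{\{d<\delta\}}\quad\text{on }\{d>\delta^2/2\}. \]
On the rest of $\partial N_\lambda$ we have $|\nabla\nu|\leq C$ and $H\geq-C$. Since $1_{\{d<\delta\}}\leq\delta/d$, we conclude that
\[ \big(\|\nabla\nu\|_{\tr}-H\big)_+\leq C\cdot 1_{B_\lambda}+\frac C{d\,|\log\delta|}. \]
Now let $\delta\to0$ and $\lambda\gg\delta^{-2}$, and apply Lemma \ref{lemma:domain}(2).
\end{proof}

\section{The structure of the target manifold}\label{sec:structure}

For closed manifolds, the results of this section are well known \cite{CG,GM}. We include the modifications needed for polyhedral boundary.

\begin{proposition}\label{prop:structure}
Let $M$ be a compact connected manifold with polyhedral boundary satisfying $(a)$ and $(b)$. Then $\widetilde M$ splits as in \eqref{eq:split}. Each $X_i$ is either a symmetric space of compact type or an odd dimensional real homology sphere. The distribution tangent to $Q$ descends to a parallel subbundle $V\subset TM$ that contains the normals of all faces.
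\end{proposition}
\begin{proof}
Let $T_1\subset T\widetilde M$ be the smallest parallel subbundle containing the normals of all faces, and let $T_0=T_1^\perp$. Since $T_0$ is tangent to the faces, their defining functions satisfy $|dx_i(v)|\leq Cx_i|v|$ for $v\in T_0$. So a geodesic tangent to $T_0$ that starts in the interior never reaches the boundary. The de Rham theorem needs completeness only for the leaves of one of the two parallel foliations \cite{PR}. We apply it to the interior of $\widetilde M$ and take metric completions. This gives $\widetilde M=Y\times Q_0$, where $Y$ is a complete leaf of $T_0$ without boundary and $Q_0$ is a leaf of $T_1$. The deck group preserves this splitting and acts cocompactly on both factors.

By the minimality of $T_1$, we have the following fact.
\begin{equation}\label{eq:noforms}
\parbox{0.8\textwidth}{If $\omega$ is a parallel form of positive degree on $Q_0$ and $\iota_v\omega=0$ for all normals $v$ of faces, then $\omega=0$.}
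\end{equation}
Indeed, the kernel of $\omega$ is a parallel subbundle containing all normals.

We claim that $Q_0$ is compact. If $\partial Q_0$ is empty, then $Q_0$ is a point. Otherwise, since the corners are convex, a boundary point nearest to an interior point lies in an open codimension one face. The argument of \cite[Theorem 1.10]{CG} then shows that the distance to $\partial Q_0$ is concave. Its superlevel sets are convex and exhaust the interior, so $Q_0$ is an Alexandrov space of non-negative curvature. If $Q_0$ were not compact, cocompactness would produce a line. Then $Q_0$ would split off a factor $\R$ by \cite[Theorem 10.5.1]{BBI}, and the corresponding parallel $1$-form would contradict \eqref{eq:noforms}.

Next we claim that $\chi(Q_0)=1$. Suppose that $H^q(Q_0;\R)\neq0$ for some $q>0$. Apply Lemma \ref{lemma:domain} to $Q_0$. Each smooth approximation carries a harmonic $q$-form $\omega_\lambda$ of $L^2$-norm one with absolute boundary conditions. The interior curvature term in the Bochner formula is non-negative by $(a)$, see \cite{GM}. The boundary term is non-negative outside $B_\lambda$ by $(b)$. Hence
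\[ \int|\nabla\omega_\lambda|^2\leq C\int_{B_\lambda}|\omega_\lambda|^2\leq C\epsilon_\lambda\Big(1+\int|\nabla\omega_\lambda|^2\Big), \]
and $\int|\nabla\omega_\lambda|^2\to0$. By Lemma \ref{lemma:domain}(3), a subsequence converges in $H^1_{\mathrm{loc}}$ away from the codimension two faces to a nonzero parallel form. The limit satisfies the boundary conditions, contradicting \eqref{eq:noforms}.

By \cite{CG}, $Y$ is the product of $\R^k$ and closed simply connected irreducible manifolds. Let the $X_i$ be those with zero Euler characteristic, and let $Q$ be the product of $Q_0$ with the others. The distribution tangent to $Q$ is invariant under the deck group.

Suppose that $X_i$ is not symmetric, and put $n=\dim X_i$. It is not Ricci flat, as otherwise it would be flat by $(a)$. By Berger's theorem, its holonomy group is $SO(n)$, $U(n/2)$ or $Sp(n/4)Sp(1)$. Its harmonic forms are parallel \cite{GM}, and $\chi(X_i)=0$ forces one of odd degree. So the holonomy group does not contain $-1$. It must be $SO(n)$ with $n$ odd, and then $X_i$ is a real homology sphere.
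\end{proof}

In the last case $X_i$ is in fact diffeomorphic to a sphere by \cite{BoWi}, but we shall not need this. Write $X=X_1\times\dots\times X_l$.

\begin{lemma}\label{lemma:covers}
There are finite covers $M_j\to M$, flat tori $\T_j^k$ and diffeomorphisms $\Psi_j\colon M_j\to\T_j^k\times X\times Q$, $j\geq1$, with the following properties. The differential $d\Psi_j$ maps $V$ isomorphically to $TQ$. At each point, its $X$-component differs by at most $C/j$ from the differential of the local projection to $X$ followed by an isometry of $X$.
\end{lemma}
\begin{proof}
The deck group lies in $\mathrm{Isom}(\R^k)\times\mathrm{Isom}(X\times Q)$, and the second group is a compact Lie group. By Bieberbach's theorem, as in \cite{CG}, the deck group has a finite index subgroup $\Lambda\cong\Z^k$ that acts on $\R^k$ as a lattice of translations. After passing to a further subgroup of finite index, $\Lambda$ acts on $X\times Q$ through a homomorphism $\alpha$ to a torus of isometries. This torus is connected, so it acts on $X$ and $Q$ separately.

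Put $M_j=\widetilde M/j\Lambda$ and $\T_j^k=\R^k/j\Lambda$. Choose bounded logarithms of the values of $\alpha$ on $j$ times a fixed basis of $\Lambda$. They define a linear map $\ell_j$ from $\R^k$ to the Lie algebra of the torus, with $\|\ell_j\|\leq C/j$ and $\exp\ell_j=\alpha$ on $j\Lambda$. The map $(y,z)\mapsto(y,\exp(-\ell_j(y))z)$ descends to the required $\Psi_j$.
\end{proof}

In particular $\chi(M)\neq0$ if and only if $k=l=0$, as stated in the introduction.

\section{Comparison bundles on compact symmetric spaces}\label{sec:symmetric}

\subsection{Comparison bundles}

Let $X$ be a closed oriented Riemannian manifold with curvature operator $R\geq0$. Since $X$ need not be spin, we allow \emph{twisted bundles}. A twisted bundle is given on the sets of a good cover. Its transition maps satisfy the cocycle condition up to the same signs as the transition maps of the local spinor bundles of $X$. If $X$ is spin, this amounts to an ordinary bundle. In general, the curvature and Chern character forms of a unitary connection are still globally defined. For graded bundles, $\ch$ denotes the difference of the Chern characters of the two parts.

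\begin{definition}
An \emph{$\epsilon$-comparison bundle} on $X$ is a $\Z_2$-graded twisted Hermitian bundle $E$ over $X\times\T^r$, for some $r\geq0$, with a unitary connection preserving the grading, such that
\begin{enumerate}[label=(E\arabic*)]
\item the class $\int_{\T^r}\ch(E)\in H^*(X;\R)$ is nonzero and has pure degree $\dim X$,
\item for every $t\in\T^r$, the curvature of $E|_{X\times\{t\}}$ is at each point within $\epsilon$, in operator norm, of an $R$-dominated form.
\end{enumerate}
We call $X$ \emph{admissible} if it has an $\epsilon$-comparison bundle for every $\epsilon>0$.
\end{definition}

By Lemma \ref{lemma:dom}(1), exterior tensor products show that a product of admissible manifolds is admissible. A flat torus $\T^k$ has the following $0$-comparison bundle, used by Lusztig \cite{Lusztig}: the line bundle over $\T^k\times\T^k$ that is flat along the first factor and has Chern character $\prod_i(1+dy_i\wedge dt_i)$. The rest of this section proves the following theorem.

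\begin{theorem}\label{thm:admissible}
Every simply connected irreducible symmetric space of compact type has a $0$-comparison bundle.
\end{theorem}

\subsection{Construction of the bundle}

Write $X=G/K$, where $G$ is compact and simply connected and $K$ is the fixed group of an involution $\sigma$. Then $K$ is connected. Let $\mathfrak g=\fk\oplus\fp$ be the eigenspace decomposition. We equip $\mathfrak g$ with the negative multiple of the Killing form that gives the metric on $\fp$.

Let $T\subset K$ be a maximal torus. The centralizer $\fh$ of $\ft$ in $\mathfrak g$ is a Cartan subalgebra. A regular element of $\ft$ determines compatible positive systems for $G$ and $K$, with half sums $\rho$ and $\rho_K$. We identify linear forms on $\ft$ with $\sigma$-invariant forms on $\fh$. The restriction of a weight $\mu$ to $\ft$ is then $\bar\mu=(\mu+\sigma\mu)/2$, and $\bar\rho=\rho$.

Let $W_\sigma$ be the centralizer of $\sigma$ in the Weyl group of $G$. It acts faithfully on $\ft$ as a reflection group, and the intersection of $\ft$ with the closed dominant chamber of $G$ is a fundamental domain \cite[\S1]{Steinberg}. It contains the Weyl group $W_K$ of $K$.

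The involution $\sigma$ permutes the fundamental weights of $G$, with exactly $r=\rk G-\rk K$ orbits of size two. Choose one weight $\varpi_i$ from each such orbit, $1\leq i\leq r$. Let $\pi_i$ be the representation of $G$ with highest weight $\varpi_i$, and put
\begin{equation}\label{eq:eta}
\eta=\rho-\sum_{i=1}^r\bar\varpi_i.
\end{equation}
The value of $\eta$ on each simple coroot is $1$ or $\frac12$. So $\eta$ is strictly dominant for $G$.

Let $\widetilde K\to K$ be the pullback of $\mathrm{Spin}(\fp)\to SO(\fp)$. A representation of $\widetilde K$ on which $-1$ acts by $-1$ defines a homogeneous twisted bundle on $X$. One example is the spin representation, which has $\rho-\rho_K$ as a highest weight. Let $W^1$ be the set of $w\in W_\sigma$ such that $w\eta$ is dominant for $K$. Since $\eta$ is regular, $W^1$ is a set of coset representatives for $W_K$. For $w\in W^1$, the form $w\eta-\rho_K$ differs from $\rho-\rho_K$ by a weight of $T$, so it is a weight of $\widetilde K$. It is dominant, because $w\eta$ is strictly dominant and integral for $\fk$. Let $U_w$ be the irreducible representation of $\widetilde K$ with this highest weight on which $-1$ acts by $-1$. Set
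\[ U=\bigoplus_{w\in W^1}U_w, \]
graded by $\det(w|_\ft)$. We also write $U$ for the associated twisted bundle with its canonical connection.

On the homogeneous bundle $G\times_K\pi_i$ with canonical connection $\nabla$, consider the connections
\[ \nabla^t_Y=\nabla_Y+t\,\pi_i(Y),\qquad Y\in\fp,\quad t\in[-1,1]. \]
The curvature of $\nabla$ is $\cF_i(Y,Y')=-\pi_i([Y,Y'])$, and that of $\nabla^t$ is $(1-t^2)\cF_i$. View sections as $K$-equivariant functions on $G$. For $t=1$, the parallel sections are $g\mapsto\pi_i(g)^{-1}v$. For $t=-1$, they are $g\mapsto\pi_i(\sigma g)^{-1}v$. We reparametrize the path so that it is constant near its ends, and glue the ends by these trivializations. This gives a bundle $E_i$ with connection over $X\times S^1$. Its clutching map is $\pi_i\circ\iota$, up to inversion, where
\[ \iota\colon X\to G,\qquad\iota(gK)=g\,\sigma(g)^{-1}. \]
Giving each $E_i$ its own circle, we define
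\[ E=U\otimes E_1\otimes\dots\otimes E_r\quad\text{over }X\times\T^r. \]

\subsection{The curvature estimate}

\begin{lemma}\label{lemma:E2}
The curvature of $E|_{X\times\{t\}}$ is $R$-dominated for every $t$.
\end{lemma}
\begin{proof}
Let $\{Z_a\}$ be an orthonormal basis of $\fk$, and put $\gamma_a(Y,Y')=\langle Z_a,[Y,Y']\rangle$. Then $R=\sum_a\gamma_a\otimes\gamma_a$. The canonical curvature associated with a representation $\tau$ of $\widetilde K$ is $-\sum_a\gamma_a\otimes\tau(Z_a)$. On a constituent of highest weight $\mu$, the Casimir operator $-\sum_a\tau(Z_a)^2$ equals $|\mu+\rho_K|^2-|\rho_K|^2$. In the spin representation, $Z_a$ acts by $\frac12c(\gamma_a)$. This gives Parthasarathy's identity \cite{Par}
\[ \tfrac14\tr R=|\rho|^2-|\rho_K|^2. \]
By Lemma \ref{lemma:dom}(2), the canonical curvature of $\tau$ is therefore $R$-dominated provided that
\begin{equation}\label{eq:casimir}
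|\mu+\rho_K|\leq|\rho|\quad\text{for every highest weight $\mu$ of $\tau$.}
\end{equation}

The curvature of $E|_{X\times\{t\}}$ is $\cF_U+\sum_i(1-t_i^2)\cF_i$. This is a convex combination of the forms $\cF_U+\sum_{i\in I}\cF_i$ with $I\subset\{1,\dots,r\}$. So it suffices to verify \eqref{eq:casimir} for $\tau=U_w\otimes\pi_I$, where $\pi_I=\bigotimes_{i\in I}\pi_i$.

The set of $T$-weights of $\pi_I$ is $W_\sigma$-invariant. Hence every highest weight $\mu$ of $\tau$ satisfies $\mu+\rho_K=w(\eta+\beta)$ for some $T$-weight $\beta$ of $\pi_I$. Put $\beta_I=\sum_{i\in I}\bar\varpi_i$. Then $\beta_I-\beta$ is a sum of restrictions of positive roots, so $\langle\eta,\beta\rangle\leq\langle\eta,\beta_I\rangle$. The dominant $W_\sigma$-conjugate $\beta'$ of $\beta$ is also a $T$-weight of $\pi_I$, so
\[ |\beta_I|^2-|\beta|^2=\langle\beta_I+\beta',\beta_I-\beta'\rangle\geq0. \]
Since dominant forms have non-negative inner products, we conclude from \eqref{eq:eta} that
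\[ |\mu+\rho_K|=|\eta+\beta|\leq|\eta+\beta_I|\leq\Big|\eta+\sum_{i=1}^r\bar\varpi_i\Big|=|\rho|.\qedhere \]
\end{proof}

\subsection{The Chern character}

Let $P\subset H^*(G;\R)$ be the space of primitive classes, and let $P^\pm$ be the $\pm1$-eigenspaces of $\sigma^*$ on $P$. Let $q\colon G\to X$ be the projection. We use two classical theorems.

\emph{Hodgkin's theorem} \cite{Hodgkin} says that $K^*(G)$ is the exterior algebra on the classes of the fundamental representations. In particular, the odd Chern characters of these representations form a basis of $P$. It follows that $\dim P^-=r$.

\emph{Cartan's theorem} \cite[Chapters X and XI]{GHV} describes $H^*(X;\R)$. The image of the Chern--Weil homomorphism is
\[ \mathcal A=\R[\ft]^{W_K}/J, \]
where $J$ is generated by the restrictions of the homogeneous $G$-invariant polynomials of positive degree. If $y_1,\dots,y_r$ are homogeneous classes whose pullbacks by $q$ form a basis of $P^-$, then $H^*(X;\R)=\mathcal A\otimes\bigwedge(y_1,\dots,y_r)$.

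\begin{lemma}\label{lemma:top}
The class $\ch(U)$ is a nonzero element of the top degree part of $\mathcal A$.
\end{lemma}
\begin{proof}
We first recall why every $W_\sigma$-invariant polynomial on $\ft$ is the restriction of a $G$-invariant polynomial. Since $G$ is simply connected, the restrictions of the fundamental weights, one from each $\sigma$-orbit, form a basis of the weight lattice of $T$. They generate the monoid of weights of $T$ that are dominant for $G$. Each of them occurs with multiplicity one as the highest $T$-weight of the corresponding fundamental character. By the usual induction on the dominance order, the restrictions of these characters generate the ring of $W_\sigma$-invariant Laurent polynomials on $T$. Every homogeneous $W_\sigma$-invariant polynomial on $\ft$ is the leading Taylor term of such a Laurent polynomial, as one sees by averaging over $W_\sigma$. The assertion follows.

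Thus $J$ is generated by the $W_\sigma$-invariants of positive degree. Let $\Pi_\sigma$ and $\Pi_K$ be the products of the linear forms defining the reflection hyperplanes of $W_\sigma$ and of $W_K$. The coinvariant algebra $\R[\ft]/\R[\ft]J$ has its top degree part spanned by $\Pi_\sigma$. It is a free $\mathcal A$-module on the $W_K$-harmonic polynomials, whose top degree part is spanned by $\Pi_K$. Hence $\Pi_\sigma/\Pi_K$ is nonzero in $\mathcal A$, and $\mathcal A$ vanishes in higher degrees.

By the Weyl character formula, $\ch(U)$ is the image in $\mathcal A$ of the power series
\[ \frac{\sum_{w\in W_\sigma}\det(w)e^{w\eta}}{\sum_{w\in W_K}\det(w)e^{w\rho_K}}. \]
Since $\eta$ is regular, the leading term of this series is a nonzero multiple of $\Pi_\sigma/\Pi_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:admissible}]
Lemma \ref{lemma:E2} gives (E2) with $\epsilon=0$. Let $b_i\in P$ be the odd Chern character of $\pi_i$. From the clutching map of $E_i$ we get $\int_{S^1}\ch(E_i)=\pm\iota^*b_i$. Therefore
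\[ \int_{\T^r}\ch(E)=\pm\ch(U)\cdot\iota^*b_1\cdots\iota^*b_r. \]
Inversion acts on $P$ by $-1$, and $\sigma\circ\iota$ is the pointwise inverse of $\iota$. Hence $\iota^*b_i=\frac12\iota^*(b_i-\sigma^*b_i)$. By Hodgkin's theorem, the classes $b_i-\sigma^*b_i$ form a basis of $P^-$. Choose a homogeneous basis $z_1,\dots,z_r$ of $P^-$ and put $y_i=\iota^*z_i$. Then $\iota^*b_1\cdots\iota^*b_r$ is a nonzero multiple of $y_1\cdots y_r$. Moreover $q^*y_i=z_i-\sigma^*z_i=2z_i$. By Cartan's theorem and Lemma \ref{lemma:top}, the class $\ch(U)\,y_1\cdots y_r$ is nonzero and has top degree in $H^*(X;\R)$. This proves (E1).
\end{proof}

\section{Comparison bundles on odd dimensional spheres}\label{sec:spheres}

\begin{proposition}\label{prop:spheres}
Let $X$ be a simply connected real homology sphere of odd dimension $n\geq3$ with $R\geq0$. If $X$ satisfies \textup{(A)}, \textup{(B)} or \textup{(C)}, then it is admissible.
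\end{proposition}

In case (A), this is essentially the family used in \cite{LSW,LZ,FSS}. In the other two cases the path of connections does not end at a flat connection, and we close it up with a section instead.

\begin{proof}
Let $\Xi=TX\oplus\R e_0$, with half spinor bundles $S^\pm$. Let $h$ be a symmetric Codazzi tensor with $0\leq\wedge^2h\leq R$. For $t\in[0,1]$, define a metric connection on $\Xi$ by
\[ \nabla^t_YZ=\nabla_YZ-t\langle hY,Z\rangle e_0,\qquad\nabla^t_Ye_0=t\,hY. \]
By the Gauss and Codazzi equations, its curvature is $R-t^2\wedge^2h$, acting on $TX$. By Lemma \ref{lemma:dom}, its spinor curvature is dominated by $R-t^2\wedge^2h$, and so by $R$.

Let $s$ be a unit section of $\Xi$ and put $b=\nabla^1s$. Let $\nabla'$ be the conjugate of $\nabla^1$ by the reflection in $s^\perp$. We continue the path by $(1-t)\nabla^1+t\nabla'$, $t\in[0,\frac12]$. The section $s$ is parallel for the last connection. Since $\nabla'_Y-\nabla^1_Y=\pm2\,s\wedge bY$, the spinor curvature along this second path is
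\begin{equation}\label{eq:path}
(1-t)\cF+t\,c(s)\cF c(s)^{-1}\pm4t(1-t)\mathcal G,\qquad\mathcal G(Y,Y')=\tfrac12c(bY\wedge bY'),
\end{equation}
where $\cF$ is the spinor curvature of $\nabla^1$. The sum of the first two terms is $(R-\wedge^2h)$-dominated.

Now traverse the whole path with $S^+$, and return along it with $S^-$. At the two ends, glue $S^+$ to $S^-$ by the parallel unitaries $c(e_0)$ and $c(s)$. This gives an ungraded twisted bundle $E$ over $X\times S^1$. By \eqref{eq:path}, it satisfies (E2) if $\mathcal G$ is within $\epsilon$ of a $\wedge^2h$-dominated form.

The class $\int_{S^1}\ch(E)$ has odd degree, so it lies in $H^n(X;\R)$. Recall that $\ch(S^+)-\ch(S^-)=\pm e(\Xi)\widehat A(\Xi)^{-1}$. Hence the integral of this class over $X$ is, up to sign, the relative Euler number $d(s)$. This is the signed number of zeros of a generic section of $\Xi$ over $X\times[0,1]$ that equals $e_0$ and $s$ at the two ends. It remains to choose $h$ and $s$ so that $d(s)\neq0$ and $\mathcal G$ is as required.

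\emph{Case} (A). Let $h$ be the shape operator, and let $s$ be a constant unit vector in $\Xi=X\times\R^{n+1}$. Then $b=0$. The section $(1-t)e_0+ts$ vanishes where $t=\frac12$ and the Gauss map equals $-s$. So $d(s)=\pm1$.

In the other two cases we take
\[ s=\cos\theta(r)\,e_0-\sin\theta(r)\,\partial_r, \]
where $r$ is a distance function and $\theta$ increases from $0$ to $\pi$. Put $X_+=\{\theta=\pi\}$. Perturb $(1-t)e_0+ts$ near $X_+\times\{\frac12\}$ by a generic vector field that agrees with $-\partial_r$ along $\partial X_+$. The Poincar\'e--Hopf theorem then gives $d(s)=\pm\chi(X_+)$.

\emph{Case} (B). Rescale so that $\kappa=1$, and take $h=1$. The sectional curvatures lie in $[1,a^2]$ for some $a<2$. By Klingenberg's theorem \cite{Klingenberg}, the injectivity radius is at least $\pi/a>\pi/2$. Let $r$ be the distance from a point. For small $\delta>0$, choose a smooth $\theta$ with
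\[ \theta=2r\ \text{ for }r\leq\tfrac\pi2-\delta,\qquad\theta=\pi\ \text{ for }r\geq\tfrac\pi2+\delta,\qquad0\leq\theta'\leq2. \]
Then $s$ is smooth. The set $X_+$ is the complement of a ball, so $\chi(X_+)=1$. On $X_+$ we have $b=-1$. Elsewhere,
\[ b(\partial_r)=(1-\theta')(\sin\theta\,e_0+\cos\theta\,\partial_r),\qquad b(Y)=(\cos\theta-\mu\sin\theta)Y, \]
where $Y$ is a principal direction of the distance sphere with principal curvature $\mu$. These images are mutually orthogonal. Thus $\|b\|\leq1$ provided that
\[ -\tan(\theta/2)\leq\mu\leq\cot(\theta/2). \]
Hessian comparison gives $a\cot(ar)\leq\mu\leq\cot r$. The upper bound follows because $\theta\leq2r$. For $r\leq\frac\pi2-\delta$, the lower bound follows from $a\cot(ar)\geq2\cot2r\geq-\tan r$. For $|r-\frac\pi2|\leq\delta$, we have $\mu\geq-C$ with $C$ independent of small $\delta$, while $\tan(\theta/2)\geq\cot\delta$. So $\|b\|\leq1$ when $\delta$ is small.

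Now apply Lemma \ref{lemma:dom}(2) with the $2$-forms $e^i\wedge e^j$ and the endomorphisms $\tau_{ij}=\frac12c(be_i\wedge be_j)$, which satisfy $-\tau_{ij}^2\leq\frac14$. It shows that $\mathcal G$ is $\wedge^2h$-dominated.

\emph{Case} (C). Take $h=0$. The given hypersurface $\Sigma$ separates $X$, and we let $r$ be the signed distance to it. Let $\theta$ increase from $0$ to $\pi$ on $[\delta^2,\delta]$, with $|\theta'|\leq C/(r|\log\delta|)$. Since $\Sigma$ is totally geodesic, we have $|b(Y)|\leq Cr|Y|$ for $Y\perp\partial_r$. Also $|b(\partial_r)|=|\theta'|$. Hence $\|\mathcal G\|\leq C/|\log\delta|$, which is less than $\epsilon$ for small $\delta$. Finally $\chi(X_+)=\frac12\chi(\Sigma)\neq0$, because $n$ is odd.
\end{proof}

\section{Fredholm index of the twisted Dirac operators}\label{sec:index}

Return to the setting of Section \ref{sec:smooth}. Suppose that $W$ and $V$ are oriented, and that $\dim W$ and $\rk V$ are even. Suppose also that $\cS$ is $\Z_2$-graded and is locally the graded tensor product of the spinor bundle of $TW\oplus V$ and a graded bundle $E$ with connection. Let $D_\pm$ be the Dirac operator with the boundary condition $\cB\varphi=\pm\varphi$. Since $\cB$ is even, $D_\pm$ has a graded index. Write $e(V,\nu)\in H^*(W,\partial W)$ for the relative Euler class.

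\begin{lemma}\label{lemma:index}
Up to a sign depending on conventions,
\[ \ind D_++\ind D_-=2\int_W\widehat A(W)\,\widehat A(V)^{-1}e(V,\nu)\ch(E). \]
\end{lemma}
\begin{proof}
Both sides are invariant under deformations of the metric and the connections. So we may assume that all data are products near $\partial W$ and that $\nu$ is parallel. Form the double of $W$. Glue the two copies of $V$ by the reflection in $\nu^\perp$, and the two copies of $\cS$ by $\cB$. Conjugation by $\cB$ reverses $\bar c(u)$ and $c(\nu)$ and fixes the other Clifford generators. So we obtain a graded Dirac bundle of the same kind on the double.

A harmonic section on the double is a pair $(\varphi,\varphi')$ of harmonic sections on $W$ with $\varphi'=\cB\varphi$ on $\partial W$. The map $(\varphi,\varphi')\mapsto(\varphi+\varphi',\varphi-\varphi')$ identifies the space of such pairs with $\ker D_+\oplus\ker D_-$ and respects the gradings. Now apply the Atiyah--Singer theorem for Clifford modules \cite[Theorem 4.3]{BGV} to the double. The two halves contribute equally. On each half, the Euler form of $V$ vanishes near $\partial W$ and represents $e(V,\nu)$.
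\end{proof}

Let $V\subset TM$ be the subbundle from Proposition \ref{prop:structure}. Let $N_p=N_{\lambda_p}$ and $\nu_p$ be as in Lemma \ref{lemma:section}.

\begin{proposition}\label{prop:solution}
Assume $(a)$--$(c)$, and assume that $\dim Q$ is even. Let $f$ be a spin polytope map with $\deg_{\widehat A}(f)\neq0$ that satisfies the hypotheses of Lemma \ref{lemma:section}. For each large $p$ there are a finite cover $\widehat N_p\to N_p$, a flat torus $\T^r$ and a bundle $\cS$ over $W=\widehat N_p\times\T^r$ as in Section \ref{sec:smooth}, with Clifford actions of $TW$ and $f^*V$, such that
\begin{enumerate}[label=$(\arabic*)$]
\item $\|\cK\|\leq\frac14\Sc_f+\frac1p$,
\item the equation $D\varphi=0$ has a nonzero solution that satisfies one of the two boundary conditions defined by $\nu_p$,
\item if $M$ is flat, the twisting curvature vanishes on pairs of vectors tangent to $\widehat N_p$.
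\end{enumerate}
\end{proposition}
\begin{proof}
By Proposition \ref{prop:structure}, Theorem \ref{thm:admissible} and Proposition \ref{prop:spheres}, the product $X=X_1\times\dots\times X_l$ is admissible. Choose an $\epsilon$-comparison bundle on $X$. Tensor it with Lusztig's line bundle for the torus $\T^k_j$ of Lemma \ref{lemma:covers}, and pull it back by $\Psi_j$. This gives a twisted bundle $E$ over $M_j\times\T^r$.

Let $\widehat N\to N$ be the pullback of the cover $M_j\to M$, and let $\widehat N_p$ be the preimage of $N_p$. The lift $\widehat N\to M_j$ of $f$ has the same $\widehat A$-degree as $f$, and we denote it by $f$ again. It is smooth on $\widehat N_p$. The bundle $V$ is oriented on $M_j$. Since $f$ is a spin map, $w_2(TW\oplus f^*V)$ is the pullback of $w_2(X)$. Hence the local spinor bundles of $TW\oplus f^*V$, tensored with $f^*E$, glue to a graded bundle $\cS$ over $W$. By (E1), we have $r\equiv k+\dim X\equiv\dim M\pmod2$. Also $\dim N\equiv\dim M\pmod4$, because $\deg_{\widehat A}(f)\neq0$. So $\dim W$ is even.

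The twisting curvature is the pullback of the sum of the spinor curvature of $V$ and the curvature of $E$. Let $R_Q$ and $R_X$ be the parts of the curvature operator $R$ of $M$ that belong to $Q$ and $X$, so that $R=R_Q+R_X$. The spinor curvature of $V$ is $R_Q$-dominated. By Lemma \ref{lemma:covers}, for large $j$ the curvature of $E$ on each slice $M_j\times\{t\}$ is within $2\epsilon$ of an $R_X$-dominated form. By Lemma \ref{lemma:dom}(1), the terms of $\cK$ with both directions tangent to $\widehat N_p$ have total norm at most $\frac14\Sc_f+C\epsilon$. Here $C$ depends only on the dimensions and on the Lipschitz constant of $f$. The remaining terms tend to zero when the metric of $\T^r$ is scaled up. We choose first $\epsilon$, then $j$, and then the scale, and obtain (1). If $M$ is flat, then $X$ is a point and $V$ is flat, which gives (3).

By Lemma \ref{lemma:section}(1), the section $\nu_p$ is homotopic to $\xi$. Represent $e(V,\xi)$ by a form that vanishes on a fixed neighborhood of the boundary of $M_j$, independent of $j$. For large $p$, its pullback is supported in the interior of $\widehat N_p$. Under $\Psi_j$, the class $e(V,\xi)$ corresponds to $\pm\chi(Q)[Q]$, by the Poincar\'e--Hopf theorem. Together with (E1), this shows that
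\[ \widehat A(V)^{-1}e(V,\xi)\int_{\T^r}\ch(E)=c\,[M_j]\quad\text{for some }c\neq0. \]
Lemma \ref{lemma:index} now gives $\ind D_++\ind D_-=\pm2c\deg_{\widehat A}(f)\neq0$. This proves (2).
\end{proof}

\section{Proofs of Theorem \ref{thm:main}, Corollary \ref{cor:special} and Theorem \ref{thm:symmetric}}\label{sec:proofs}

We first prove a comparison theorem whose hypotheses are weaker than those of Theorem \ref{thm:main}, in view of \eqref{eq:weak}.

\begin{theorem}\label{thm:core}
Assume $(a)$--$(c)$, and let $f\colon N\to M$ be a spin polytope map with $\deg_{\widehat A}(f)\neq0$. If
\[ \Sc(\bar g)\geq\Sc_f,\qquad H_{\bar g}\geq H_f,\qquad\theta_{ij}(\bar g)\leq\theta_{ij}(g)\circ f, \]
then all three are equalities. If $g$ is flat, then $\bar g$ is Ricci flat.
\end{theorem}
\begin{proof}
Replacing $f$ by $f\times\mathrm{id}\colon N\times[0,1]\to M\times[0,1]$ preserves the hypotheses, and it does not change $\Sc_f$ or $H_f$ on the old faces. So we may assume that $\dim Q$ is even.

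Let $\varphi_p$ be the solution from Proposition \ref{prop:solution}, with $L^2$-norm one. For $y\in N_p$, define $w_p(y)\geq0$ and $G_p(y)$ by
\[ w_p(y)^2=\sum_{\hat y}\int_{\T^r}|\varphi_p(\hat y,t)|^2\,dt,\qquad G_p(y)=\sum_{\hat y}\int_{\T^r}|\nabla\varphi_p(\hat y,t)|^2\,dt, \]
where $\hat y$ runs over the preimages of $y$ in $\widehat N_p$. Then $\int w_p^2=1$, and $|\nabla w_p|^2\leq G_p$ by Kato's inequality. Lemma \ref{lemma:bochner}, Lemma \ref{lemma:section}(3) and Proposition \ref{prop:solution}(1) give
\begin{multline*}
\int_{N_p}G_p+\frac14\int_{N_p}\big(\Sc(\bar g)-\Sc_f\big)w_p^2+\frac12\int_{\partial N_p}\big(H-\|\nabla\nu_p\|_{\tr}\big)_+w_p^2\\
\leq\frac1p+\frac{\epsilon_p}2\Big(1+\int_{N_p}G_p\Big).
\end{multline*}
So the three non-negative terms on the left tend to zero. By Lemma \ref{lemma:domain}(3), the functions $w_p$ converge locally to a positive constant, both in the interior and on the open faces. By Lemma \ref{lemma:section}(2), it follows that $\Sc(\bar g)=\Sc_f$ and $H_{\bar g}=H_f$.

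For the angles, we use a quantitative form of an observation of Wang and Xie \cite{WX}. Let $u,u'\in TW$ and $v,v'\in f^*V$ be unit vectors at one point. Suppose that $\psi$ and $\psi'$ satisfy the boundary conditions defined by $(u,v)$ and $(u',v')$, with the same sign. These conditions read
\[ \big(\pm\bar c(u)+\sqrt{-1}\,c(v)\big)\psi=0,\qquad\big(\pm\bar c(u')+\sqrt{-1}\,c(v')\big)\psi'=0. \]
Apply the sum of the two operators to $\psi$ and take norms. We obtain
\begin{equation}\label{eq:angle}
\big|\,|u+u'|-|v+v'|\,\big|\cdot|\psi|\leq2|\psi-\psi'|.
\end{equation}
Suppose that $\theta_{ij}(\bar g)<\theta_{ij}(g)\circ f$ at a point $z$ of an open codimension two face. Then $|u_i+u_j|<|v_i+v_j|$ at $z$. In a chart near $z$, consider the circular arcs around this face that run from $\bar F_i$ to $\bar F_j$ and have radius between $\delta$ and $2\delta$. They fill a region $O$. Fix $\delta$ so small that the strict inequality persists, uniformly, after parallel transport along each arc. For large $p$, the region $O$ lies in $N_p$, and $\nu_p$ equals $v_i$ and $v_j$ at the ends of the arcs. Parallel transport respects both Clifford actions. So \eqref{eq:angle} gives
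\[ \sup|\varphi_p|^2\leq C\int|\nabla\varphi_p|^2 \]
along each lift of each arc, with $C$ independent of $p$. Integrating over the arcs and over $\T^r$, we get $\int_Ow_p^2\leq C\int_OG_p\to0$. This is a contradiction, so the dihedral angles agree.

Finally, suppose that $g$ is flat. Let $Y$ be a vector field with compact support in the interior of $N$, and let $\{e_i\}$ be an orthonormal frame of $TN$. By Proposition \ref{prop:solution}(3) and the Ricci identity for spinors,
\[ \sum_i\bar c(e_i)\big(\nabla^2_{e_i,Y}-\nabla^2_{Y,e_i}\big)\varphi_p=\pm\tfrac12\,\bar c(\Ric_{\bar g}Y)\varphi_p. \]
Pair this with $\bar c(\Ric_{\bar g}Y)\varphi_p$ and integrate by parts. We obtain
\[ \int_{N_p}|\Ric_{\bar g}Y|^2w_p^2\leq C\int_W|\nabla\varphi_p|\big(|\varphi_p|+|\nabla\varphi_p|\big)\longrightarrow0. \]
Hence $\bar g$ is Ricci flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
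The three equalities and part (III) follow from Theorem \ref{thm:core} and \eqref{eq:weak}. For (I) and (II) we follow \cite{GS,Listing,WXY}.

Assume that $\Ric(g)>0$, and put $m=\dim M\leq\dim N$. At a given point, let $\mu_1\geq\dots\geq\mu_m\geq0$ be the singular values of $df$. Let $e_1,\dots,e_m$ be a corresponding orthonormal basis of $TM$, with sectional curvatures $K_{ij}\geq0$. The equality $\Sc_f=\|\wedge^2df\|\cdot\Sc(g)\circ f$ says that
\[ \sum_{i<j}\big(\mu_1^2\mu_2^2-\mu_i^2\mu_j^2\big)K_{ij}=0. \]
So $\mu_i\mu_j=\mu_1\mu_2$ whenever $K_{ij}>0$. Suppose that $\mu_1\mu_2>0$. Since $\Ric(e_m,e_m)>0$, we get $\mu_2=\dots=\mu_m$. If moreover $\Ric(e_1,e_1)<\frac12\Sc(g)$, then $K_{ij}>0$ for some $i,j\geq2$, and so $\mu_1=\mu_2$. Under the hypothesis of (I), the equality in $(1)$ gives $\mu_1=\mu_2$ directly.

Now let $\dim N=m$, and put $q=\|\wedge^2df\|=\Sc(\bar g)/(\Sc(g)\circ f)$. This function is bounded, and it is smooth on $N\setminus N^{(3)}$. In both (I) and (II), we have shown that $f^*g=q\bar g$ on $\{q>0\}$. Write $q=e^{2v}$ there. We compare the equalities in $(1)$ and $(2)$ with the formulas for a conformal change of metric. This gives
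\[ 2\Delta v+(m-2)|dv|^2=0,\qquad\partial_uv=0\ \text{ on the faces}. \]
Consequently $w=q^m$ satisfies $\Delta w\geq0$ and the Neumann condition on all of $N\setminus N^{(3)}$. For every cut-off function $\phi$ vanishing near $N^{(3)}$, we then have
\[ \int\phi^2|\nabla w|^2\leq4\int w^2|\nabla\phi|^2. \]
Since $N^{(3)}$ has zero capacity, $q$ is a constant $c$. This constant is positive, because $\deg_{\widehat A}(f)\neq0$. Thus $f\colon(N,c\bar g)\to(M,g)$ is a proper local isometry between the interiors, and hence a covering. Passing to metric completions, we see that $f$ is a Riemannian covering of $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:special}]
The hypotheses imply those of Theorem \ref{thm:main}. Hence
\[ \Sc(\bar g)=\|\wedge^2df\|\cdot\Sc(g)\circ f\leq\Sc(g)\circ f\leq\Sc(\bar g), \]
and the mean curvatures are treated in the same way. If $\Ric(g)>0$, it follows that $\mu_1\mu_2=1$, and then $\mu_2=\dots=\mu_m$ by the previous proof. Either of the additional assumptions gives $\mu_1=\mu_2$. So all the $\mu_i$ equal $1$, and $f$ is a Riemannian submersion.
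\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symmetric}]
A locally symmetric space of non-negative sectional curvature has non-negative curvature operator and has no exceptional factor. So Corollary \ref{cor:special} applies. If there is no Euclidean factor, then $\widetilde M$ is a product of Einstein manifolds with positive scalar curvature. In that case $0<\Ric(g)<\frac12\Sc(g)\,g$, unless $\dim M=2$. For the last assertion, take $f$ to be the identity map.
\end{proof}

\begin{remark}
Condition $(c)$ was used only to know that the exceptional factors are admissible. Theorem \ref{thm:main} would therefore hold without $(c)$ if every odd dimensional sphere with non-negative curvature operator were admissible. We do not know whether this is true.
\end{remark}

\end{document}
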